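\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newtheorem*{rigidthm}{Rigidity Theorem}
\newtheorem*{paralemma}{Parapuzzle Lemma}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}

\begin{document}

\title[A short proof of combinatorial rigidity]
{A short proof of combinatorial rigidity\\ for unicritical polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Avila, Kahn, Lyubich and Shen proved that a polynomial $z^d+c$ with
connected Julia set is combinatorially rigid, provided its cycles are
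repelling and it is not infinitely renormalizable. We give a short proof
of this theorem, including the complex bounds on which it rests. The bounds
come from averaging hyperbolic area along an orbit, and the Maximum
Principle carries them to the parameter plane. We do not use the Covering
Lemma, the Quasi-Additivity Law or the quasiconformal pullback argument.
\end{abstract}

\maketitle

\section{Introduction}

Fix a degree $d\ge 2$. The \emph{Multibrot set} $\MM$ consists of the
parameters $c\in\C$ for which
$$
   f_c(z)=z^d+c
$$
has connected Julia set. A map $f_c$ is called \emph{combinatorially rigid}
if the landing pattern of its external rays determines $c$ (see
\S\ref{comb} and \S\ref{final} for the definitions). The conjecture that
$\MM$ is locally connected amounts to the rigidity of all non-hyperbolic
maps. For $d=2$ the following case of it is due to Yoccoz (see \cite{H}).
For general $d$ it is the main result of Avila, Kahn, Lyubich and Shen
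\cite{AKLS}.

\begin{rigidthm}
Let $c\in\MM$. Assume that every periodic point of $f_c$ is repelling and
that $f_c$ is at most finitely renormalizable. If $f_{\tilde c}$ is
combinatorially equivalent to $f_c$, then $\tilde c=c$.
\end{rigidthm}

The proof in \cite{AKLS} starts from the complex bounds of Kahn and Lyubich
\cite{KL2}, which depend on their Quasi-Additivity Law and Covering Lemma
\cite{KL1}. The bounds are moved to a second nest of puzzle pieces, where
they control a Teichm\"uller distance. A pullback argument then produces a
quasiconformal conjugacy, and a deformation argument ends the proof. The
later treatments \cite{KvS,PT}, which allow several critical points, combine
the Covering Lemma with the enhanced nest of \cite{KSS}, and they too
construct a quasiconformal conjugacy. Recently Drach \cite{Dr} shortened the
first of these steps: he proved the Covering Lemma by the hyperbolic area
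method, which Ye \cite{Ye} had introduced for wandering domains.

Our proof has two steps. In the first, we apply hyperbolic area directly to
the puzzle. The map preserves this area up to an error of total mass
$2\pi(d-1)$ at each depth. When we average along an orbit of pieces with
bounded overlap, these errors contribute a bounded amount, however long the
orbit is. This gives a recursion $w_{k+3}\le C(1+\sqrt{w_k})$ for the
inverse moduli in any nest that never passes to a first child. In the second
step, we compare the critical orbit with two boundary points of one small
piece, as functions of $c$. The Maximum Principle then yields definite
annuli in the parameter plane, so the parapuzzle pieces shrink.

Apart from classical function theory, we quote only the combinatorial
description of rays, puzzles and parapuzzles recalled in \S\ref{comb}, and
the straightening homeomorphism, which enters the definition of
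combinatorial equivalence for renormalizable maps. No complex bound and no
rigidity statement is quoted from \cite{AKLS,KL1,KL2} or their sequels.

Several ideas are borrowed. That a critical point costs a bounded amount of
hyperbolic area is the principle of \cite{Ye,Dr}, and Lemma~\ref{length} is
a crude form of the passage from area to modulus in \cite{Dr}. From
\cite{KL2} we take the plan of comparing a deep piece with many of its
images, so that a small modulus forces a smaller one at an earlier level.
Our use of bounded overlap imitates the proofs of real bounds for interval
maps. Children of puzzle pieces and the shrinking of parapuzzle pieces go
back to Branner, Hubbard and Yoccoz, see \cite{H,M,R}. Finally, it is
observed in \cite[\S2]{ALS}, in a situation of degree one, that a
\emph{large} modulus passes to the parameter plane by a holomorphic
rescaling. Moduli that are only bounded below are handled there by
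quasiconformal maps. Here we make them large at the price of a bounded
degree.

The complex bounds are proved in \S\ref{sec bounds}. In \S\ref{sec puzzle}
we set up the puzzle and let it move with the parameter. The Rigidity
Theorem is proved in \S\ref{sec max}.

\medskip
{\bf Notation and terminology.}
A \emph{disk} is a bounded simply connected domain in $\C$, and $\D$ is the
unit disk. Hyperbolic metrics have curvature $-1$, and $\area_V$ is the
hyperbolic area in $V$. For disks $B\Subset V$, we let $\mod(V,B)$ be the
extremal distance from $\overline B$ to $\partial V$, that is, the modulus
of the annulus between them. We use the Gr\"otzsch Inequality
$\mod(V,B)\ge\mod(V,A)+\mod(A,B)$ for $B\Subset A\Subset V$. We also use
the rule
\begin{equation}\label{rule}
   \mod(A,B)\ge\frac{\mod(V,B')}{\deg F}
\end{equation}
for a proper holomorphic map $F:A\to V$ with $F(B)\subset B'\Subset V$. It
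holds because composition with $F$ multiplies Dirichlet integrals by
$\deg F$. All constants may depend on $d$.

\section{Hyperbolic area and complex bounds}\label{sec bounds}

Let $V_0\ni0$ be a disk, and let $D_i\Subset V_0$ be pairwise disjoint disks
with $\mod(V_0,D_i)\ge\eps>0$. An \emph{$\eps$-box map} is a holomorphic map
$g:\bigcup D_i\to V_0$ such that $g:D_i\to V_0$ is a conformal isomorphism
if $0\notin D_i$, and is a covering of degree $d$ branched only at $0$ if
$0\in D_i$.

The \emph{pieces of depth $n$} are the components of $g^{-n}(V_0)$. They are
disks, and if two distinct pieces meet, then the deeper one is compactly
contained in the other. A piece is \emph{critical} if it contains $0$. A
piece of depth $n\ge1$ is mapped properly onto a piece of depth $n-1$, with
degree $d$ if it is critical and with degree $1$ otherwise.

Let $V$ be a critical piece. A piece $A$ is a \emph{pullback} of $V$ if
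$g^t(A)=V$ for some $t\ge0$. In this case each $g^j(A)$, $0\le j\le t$, is
contained in $V$ or disjoint from it. If $A\subset V$, its \emph{rank} in
$V$ is
$$
   r=\#\{0\le j<t:\ g^j(A)\subset V\}=\#\{0<j\le t:\ g^j(A)\subset V\}.
$$
Note that $\deg(g^t|A)\le d^r$. If $R$ is the first return map to $V$, the
pieces of rank $r$ are the components of the domain of $R^r$. So a piece of
rank $r+r'$ lies in a piece of rank $r$, and $R^r$ maps it onto a piece of
rank $r'$.

A \emph{child} of $V$ is a critical pullback that is mapped onto $V$ with
degree exactly $d$. The \emph{first} child is the one of rank $1$. We call
all other children \emph{late}. A \emph{late nest} is a sequence
$V_0\supset V_1\supset\dots\supset V_m$ that starts with the range of $g$
and in which each $V_{k+1}$ is a late child of $V_k$.

\begin{thm}\label{bounds}
For every $\eps>0$ there is $\delta>0$ such that the following holds for
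every late nest $V_0\supset\dots\supset V_m$ of an $\eps$-box map. If
$0\le k<k+N\le m$ and $L\subset V_k$ is a pullback of $V_{k+N}$, then
$$
   \mod(V_k,L)\ge N\delta .
$$
\end{thm}

The heart of the proof is an area estimate that does not involve the nest.

\begin{lemma}\label{area}
Let $V$ be a critical piece of depth $n$, and let $A$ be a piece of rank $4$
in $V$, with $g^t(A)=V$. If $t\ge2n$, then $\area_V(A)\le C(\eps)$.
\end{lemma}

\begin{proof}
Put $A_j=g^j(A)$. \emph{No point belongs to more than four of the pieces
$A_0,\dots,A_{t-1}$.} Indeed, pieces with a common point are nested, say
$A_{j_1}\subset\dots\subset A_{j_p}$ with $j_1<\dots<j_p<t$. Applying
$g^{t-j_p}$, we find $p$ moments $j\in(0,t]$ with $A_j\subset V$. So
$p\le4$.

Let $\mu_i$ be the area form on $g^{-i}(V_0)$ that is hyperbolic on each
component, and let $\nu_i=\mu_i-g^*\mu_{i-1}$. By the Schwarz Lemma,
$\mu_i\ge\mu_{i-1}$ and $\nu_i\ge0$ on $g^{-i}(V_0)$. The form $\nu_i$
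vanishes on the non-critical pieces of depth $i$. If there is a critical
one, then $g$ becomes $z\mapsto z^d$ when this piece and its image are
suitably uniformized by $\D$. So the total mass of $\nu_i$ is at most
$$
   \lim_{r\to1}\,4\pi\Big(\frac{r^2}{1-r^2}-\frac{d\,r^{2d}}{1-r^{2d}}\Big)
   =2\pi(d-1).
$$
Also, $\mu_0(D_i)\le a=a(\eps)$ for all $i$, since $\mod(V_0,D_i)\ge\eps$
bounds the hyperbolic diameter of $D_i$ in $V_0$.

Let $n\le l<t$. On $A$ we have
$$
   \mu_n\le\mu_l=(g^l)^*\mu_0+\sum_{i=1}^l(g^{l-i})^*\nu_i .
$$
All the iterates here have degree at most $d^4$ on $A$, and $A_l$ lies in a
piece of depth $1$. Hence
$$
   \mu_n(A)\le d^4\Big(a+\sum_{i=1}^l\nu_i(A_{l-i})\Big).
$$
Now average over the $t-n\ge t/2$ values of $l$, and use the bound on the
overlap:
$$
   \area_V(A)=\mu_n(A)
   \le d^4\Big(a+\frac2t\sum_{i=1}^{t-1}\sum_{j=0}^{t-1}\nu_i(A_j)\Big)
   \le d^4\big(a+16\pi(d-1)\big).
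$$
In the double sum, $\nu_i$ is extended by zero outside its domain.
\end{proof}

\begin{lemma}\label{length}
There is an absolute constant $C$ such that for any disks
$B\Subset A\Subset V$,
$$
   \frac1{\mod(V,B)}\le C\bigg(1+\sqrt{\frac{\area_V(A)}{\mod(A,B)}}\,\bigg).
$$
\end{lemma}

\begin{proof}
We work in the hyperbolic metric of $V$. By the length-area inequality, the
annulus between $\overline B$ and $\partial A$ contains a Jordan curve
$\gamma$ that surrounds $B$ and whose length $\ell$ satisfies
$\ell^2\le\area_V(A)/\mod(A,B)$. The $1$-neighborhood $E$ of $\gamma$ is
covered by at most $1+\ell$ balls of radius $2$, so
$\area_V(E)\le C(1+\ell)$. Any path from $\overline B$ to $\partial V$
crosses $\gamma$, and hence has length at least $1$ inside $E$. By the
definition of extremal length, $\mod(V,B)\ge1/\area_V(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}]
Let $n_k$ be the depth of $V_k$. We first check that
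\begin{equation}\label{time}
   \text{no point of $V_k$ returns to $V_k$ in fewer than $n_k/2$ iterates.}
\end{equation}
This is trivial for $k=0$. Assume it for $k$, and let $t=n_{k+1}-n_k$. Since
$V_{k+1}$ has rank at least $2$ in $V_k$, we have $t\ge n_k$, that is,
$t\ge n_{k+1}/2$. For $0<j<t$, the piece $g^j(V_{k+1})$ is non-critical and
less deep than $V_{k+1}$, so it is disjoint from $V_{k+1}$. This proves
\eqref{time}.

For $k<m$, let $w_k$ be the supremum of $1/\mod(V_k,B)$ over the pieces $B$
of rank $2$ in $V_k$. The map $g^{n_k}:V_k\to V_0$ has degree $d^k$ and
sends each such $B$ into some $D_i$. So $w_k\le d^k/\eps$ by \eqref{rule}.

Let $B$ be a piece of rank $6$ in $V_k$, and let $A\supset B$ be the piece
of rank $4$, with $g^t(A)=V_k$. By \eqref{time}, $t\ge2n_k$, so
Lemma~\ref{area} applies to $A$. Since $g^t(B)$ has rank $2$, \eqref{rule}
gives $1/\mod(A,B)\le d^4w_k$. By Lemma~\ref{length},
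\begin{equation}\label{six}
   \frac1{\mod(V_k,B)}\le C_1(1+\sqrt{w_k}),\qquad C_1=C_1(\eps).
\end{equation}
The same bound follows for pieces of rank greater than $6$.

Now suppose $k+3<m$, and let $B'$ have rank $2$ in $V_{k+3}$. Consider the
iterate $F=g^{n_{k+3}-n_k}:V_{k+3}\to V_k$, which has degree $d^3$. By
\eqref{time}, $B'$ needs at least $n_{k+3}$ iterates to be mapped onto
$V_{k+3}$. So $F(B')$ is still a pullback of $V_{k+3}$, and its orbit goes
on through $V_{k+3}$, $V_{k+2}$, $V_{k+1}$ and $V_k$. Each of the last three
passages includes at least two returns to $V_k$, because the children are
late. Thus $F(B')$ has rank at least $6$ in $V_k$. By \eqref{rule} and
\eqref{six},
$$
   w_{k+3}\le d^3C_1(1+\sqrt{w_k}).
$$
Since $w_k\le d^2/\eps$ for $k\le2$, all the $w_k$ are bounded by a constant
$1/\delta$ that depends only on $\eps$.

A pullback of $V_{k+1}$ contained in $V_k$ has rank at least $2$ in $V_k$,
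so the theorem holds for $N=1$. If $N>1$, let $j\ge0$ be the first moment
with $g^j(L)\subset V_{k+1}$, and let $L'\supset L$ be the piece with
$g^j(L')=V_{k+1}$. Then $L'\subset V_k$ and $g^j|L'$ is univalent. Therefore
$$
   \mod(V_k,L)\ge\mod(V_k,L')+\mod(L',L)\ge\delta+\mod(V_{k+1},g^j(L)),
$$
and we conclude by induction on $N$.
\end{proof}

\section{Puzzle and parapuzzle}\label{sec puzzle}

\subsection{Combinatorial background}\label{comb}

This subsection collects the standard facts that we quote.

Let $G_c$ be the Green function of the filled Julia set $K(f_c)$. The
B\"ottcher coordinate $\varphi_c(z)$ is defined for $G_c(z)>G_c(0)$ and is
holomorphic in $(c,z)$. It satisfies $\log|\varphi_c|=G_c$ and
$\varphi_c\circ f_c=(\varphi_c)^d$. The map $\Phi(c)=\varphi_c(c)$ is a
conformal isomorphism $\C\sm\MM\to\C\sm\overline\D$, which defines the
parameter rays and equipotentials. By the \emph{Landing Theorem}, a
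parameter ray of strictly preperiodic angle lands at $c$ if and only if $0$
is strictly preperiodic for $f_c$ and the dynamical ray of the same angle
lands at the critical value. See \cite{DH1} and \cite[Theorem 1.1]{EMS}.

Until \S\ref{final}, we fix a non-renormalizable map $f=f_{c_0}$,
$c_0\in\MM$, all of whose periodic points are repelling. (As in \cite{AKLS},
a renormalization is either satellite or primitive, see
\cite[\S2.3]{KL2}.) The map $f$ has a fixed point $\alpha$ at which $q\ge2$
cyclically permuted rays land. Let $\Gamma$ be the union of these rays and
$\alpha$. It has a continuation $\Gamma_c$, with the same angles and a
repelling fixed point $\alpha_c$, over a parameter domain called the
\emph{wake}.

For $c$ in the wake with $G_c(0)<1$, the \emph{puzzle pieces of depth $n$}
are the components of
$$
   f_c^{-n}\big(\{G_c<1\}\sm\Gamma_c\big).
$$
They are open disks. If two of them meet, then the deeper one is contained
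in the other, though not always compactly. We use for them the terminology
of \S\ref{sec bounds}, with depth now counted in iterates of $f_c$.

A map $f_{\tilde c}$, $\tilde c\in\MM$, is \emph{combinatorially equivalent}
to $f$ if $\tilde c$ lies in the same wake and, for every $n$, two rays of
$f_{\tilde c}^{-n}(\Gamma_{\tilde c})$ land together exactly when the rays
of $f$ with the same angles do. In other words, the pieces of the two maps
are bounded by rays with the same angles.

Assume, again until \S\ref{final}, that the orbit of $0$ under $f$ misses
$\alpha$. Then the pieces of $f$ are Jordan disks, and there is a critical
piece $Y^n$ of every depth $n$. Since $f$ is not satellite renormalizable,
there is a first $l\ge1$ with $f^{lq}(0)\notin Y^1$, and for $n_*=lq$ we
have
\begin{equation}\label{start}
   Y^{n_*+1}\Subset Y^{n_*}.
\end{equation}
For \eqref{start} and for the next statement see \cite[\S3]{ALS}, or
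\cite{H,R} when $d=2$. They are combinatorial facts about a finite depth,
and their proofs involve neither complex bounds nor rigidity.

\begin{paralemma}
There are nested Jordan disks $\De^n\ni c_0$, $n>n_*$, compactly contained
in the wake, with the following properties.
\begin{enumerate}
\item[(P1)] $\De^n$ contains every parameter combinatorially equivalent to
$c_0$.
\item[(P2)] $\De^n$ is bounded by arcs of parameter rays and equipotentials
with the same angles and heights as those bounding $f(Y^n)$. Thus
$\Phi(\De^n\sm\MM)=\varphi_{c_0}(f(Y^n)\sm K(f))$, and
$\De^m\Subset\De^n$ whenever $Y^m\Subset Y^n$.\footnote{The two boundaries
could meet only at the landing point of a ray bounding $\De^m$, of angle
$\theta$, and a ray bounding $\De^n$. By the Landing Theorem,
$d^{n-1}\theta$ would then be an angle of $\Gamma$. This is impossible,
since the dynamical ray of angle $\theta$ enters the piece $f(Y^n)$ of depth
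$n-1$.}
\item[(P3)] The boundaries of the pieces of depth at most $n$ move
holomorphically over $\De^n$. The motion $x\mapsto x(c)$ conjugates $f$ to
$f_c$ and preserves the Green function. It induces a bijection
$P\mapsto P(c)$ between these pieces and those of $f_c$, which respects
depth, inclusion, the dynamics and the property of being critical.
\item[(P4)] If $c\in\partial\De^n$, then no piece of $f_c$ of depth $n$
contains $0$.
\end{enumerate}
\end{paralemma}

For a critical piece $V=Y^n$ we also write $\De(V)=\De^n$.

\subsection{Motion of univalent pullbacks}

Pieces much deeper than $n$ still move over $\De^n$, as long as their orbits
avoid $Y^n$.

\begin{lemma}\label{motion}
Let $n>n_*$, $t\ge1$ and $s\ge0$. Let $Z_j$ be the piece of depth $n$ that
contains $f^{t+j}(0)$, and assume that $Z_j\ne Y^n$ for $0\le j<s$. Then for
$c\in\De^n$ the set
$$
   L_s(c)=\{z:\ f_c^j(z)\in Z_j(c)\ \text{ for } 0\le j\le s\}
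$$
is a piece, which $f_c^s$ maps univalently onto $Z_s(c)$. Its boundary moves
holomorphically over $\De^n$, preserving the Green function. Moreover,
$f_c^t(0)\in L_s(c)$ for $c\in\De^{n+s+t}$.
\end{lemma}

\begin{proof}
For $j<s$, $f_c$ maps $Z_j(c)$ conformally onto a Jordan disk that contains
$Z_{j+1}(c)$, and $0\notin\overline{Z_j(c)}$. Hence $f_c$ is univalent near
$\overline{Z_j(c)}$, and we get an inverse branch
$\overline{Z_{j+1}(c)}\to\overline{Z_j(c)}$. By the Implicit Function
Theorem it is locally holomorphic in $(c,z)$. The composition of these
branches maps $Z_s(c)$ onto $L_s(c)$, and it lifts the motion of
$\partial Z_s$. The last assertion holds because the inclusions
$f^{t+j}(Y^{n+s+t})\subset Z_j$, $0\le j\le s$, persist over $\De^{n+s+t}$
by (P3).
\end{proof}

\subsection{The late nest of a recurrent map}

The map $f$ is \emph{combinatorially recurrent} if the orbit of $0$ returns
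to every critical piece. It then returns to each of them infinitely often,
since $f^t(0)\in Y^n$ and $f^s(0)\in Y^{n+t}$ imply $f^{s+t}(0)\in Y^n$.

\begin{lemma}\label{nest}
If $f$ is combinatorially recurrent, then there are $\eps>0$ and critical
pieces $V_0\Supset V_1\Supset\cdots$, of depths greater than $n_*$, with the
following property. For every $m\ge1$ and $c\in\De(V_m)$, the first return
map of $f_c$ to $V_0(c)$ is an $\eps$-box map, and
$V_0(c)\supset\dots\supset V_m(c)$ is a late nest for it.
\end{lemma}

\begin{proof}
Let $U=Y^{n_*}$, let $p$ be the first return time of $0$ to $U$, and let
$V_0=Y^{n_*+p}$. By \eqref{start}, $V_0\Subset U$. The components of the
domain of the first return map to $V_0$ are pieces, and each is mapped onto
$V_0$ with degree $d$ or $1$, according to whether it is critical. We claim
that each such component $D$ satisfies
\begin{equation}\label{initial}
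   \mod(V_0,D)\ge\frac1d\mod(U,V_0)
\end{equation}
(compare \cite[Lemma 2.2]{AKLS}). Let $f^t(D)=V_0$, and let $D'\supset D$ be
the piece with $f^t(D')=U$. The pieces $f^j(V_0)$, $0<j<p$, are disjoint
from $U$, so $t\ge p$ and $D'\subset V_0$. Suppose $0\in f^j(D')$ for some
$0<j<t$. Then $f^{t-j}(0)\in U$, so $t-j\ge p$ and $f^j(D')\subset V_0$.
This is impossible, as $t$ is the first return time of $D$. Hence
$f^t:D'\to U$ has degree at most $d$, and \eqref{rule} gives
\eqref{initial}. So the first return map to $V_0$ is a box map. Its pieces
are the pullbacks of $V_0$ under $f$ that lie in $V_0$.

Next, every critical piece $V$ of this box map has a late child. Let $R$ be
the first return map to $V$, and let $W\Subset V$ be the first child. Since
$R:W\to V$ is not a renormalization of $f$, there is a least $j\ge1$ with
$R^j(0)\notin W$. Let $V'$ be the critical piece of rank $j+1$ in $V$. Then
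$R^j(V')$ is a piece of rank $1$ disjoint from $W$. For $1\le i\le j$ we
have $R^{j-i}(0)\in W$, and therefore $0\notin R^i(V')$. So $V'$ is a late
child of $V$. We may thus choose $V_{k+1}$ to be a late child of $V_k$ for
every $k\ge0$.

By (P3), the proof of \eqref{initial} applies to $f_c$ for all
$c\in\De(V_0)$. The curves $\partial U(c)$ and $\partial V_0(c)$ stay
disjoint and move continuously there. Hence $\mod(U(c),V_0(c))$ is bounded
below on $\De(V_1)\Subset\De(V_0)$, which provides $\eps$. By (P3) again,
$V_{k+1}(c)$ is a late child of $V_k(c)$ for $k<m$ and $c\in\De(V_m)$.
\end{proof}

\section{Maximum Principle Argument}\label{sec max}

In view of (P1), the main case of the Rigidity Theorem is the following
statement.

\begin{thm}\label{shrink}
Let $f=f_{c_0}$, $c_0\in\MM$, be non-renormalizable, with all periodic
points repelling, and assume that its critical orbit misses $\alpha$. Then
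$\bigcap_n\De^n=\{c_0\}$.
\end{thm}

\subsection{The recurrent case}

For recurrent maps, Theorem~\ref{shrink} follows from the next proposition
and the Gr\"otzsch Inequality.

\begin{prop}\label{para}
If $f$ is combinatorially recurrent, then there is $\eta>0$ such that
$\mod(\De^{n'},\De^{n''})\ge\eta$ for pairs $n'<n''$ with $n'$ arbitrarily
large.
\end{prop}

\begin{proof}
Take $\eps$ and the nest $(V_k)$ from Lemma~\ref{nest}, and $\delta$ from
Theorem~\ref{bounds}. Fix $N\ge1$ so large that for any disks $L\Subset V$,
$$
   \mod(V,L)\ge N\delta\quad\Longrightarrow\quad
   \diam L\le\tfrac12\dist(L,\partial V).
$$
Given $k\ge0$, put $\De=\De(V_{k+N})$ and $\De'=\De(V_{k+N+1})\Subset\De$.
Let $f^t$ be the iterate that maps $V_{k+N+1}$ onto $V_k$, with degree
$d^{N+1}$, and let
$$
   v(c)=f_c^t(0).
$$
By (P4), $v(c)\notin V_k(c)$ for $c\in\partial\De'$.

Let $s\ge0$ be the first moment with $f^{t+s}(0)\in V_{k+N}$. Apply
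Lemma~\ref{motion} with $Y^n=V_{k+N}$, noting that $Z_0\subset V_k$. For
$c\in\De$ we obtain a pullback $L(c)\subset V_k(c)$ of $V_{k+N}(c)$ whose
boundary moves holomorphically. Moreover,
$$
   v(c)\in L(c)\quad\text{for } c\in\De'':=\De^{n+s+t}\subset\De'.
$$
By Theorem~\ref{bounds}, $\mod(V_k(c),L(c))\ge N\delta$ for all $c\in\De$.
So for any $x,y\in\partial L(c_0)$,
\begin{equation}\label{half}
   \bigg|\frac{y(c)-x(c)}{v(c)-x(c)}\bigg|\le\frac12
   \qquad\text{for } c\in\partial\De'.
\end{equation}

Fix a point $x\in\partial L(c_0)$ with $\xi=G_{c_0}(x)>0$. \emph{We claim
that $v(c)-x(c)$ has at most $d^N$ zeros in $\De'$, all of them simple.}

The open set $\De_\xi=\{c\in\De:\ G_c(0)<\xi\}$ contains $c_0$. It is
connected, because by (P2) we can push $\De$ into it along the parameter
rays. On this set $\varphi_c(x(c))$ is a holomorphic function of constant
absolute value $e^\xi$, so it equals $\varphi_{c_0}(x)$. If $a\in\De'$ and
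$v(a)=x(a)$, then $d^tG_a(0)=\xi$, so $a\in\De_\xi\sm\MM$. For $c$ near $a$
we have
$$
   \varphi_c(v(c))-\varphi_c(x(c))=\Phi(c)^{d^{t-1}}-\varphi_{c_0}(x).
$$
The right-hand side has a simple zero at $a$, and hence so does
$v(c)-x(c)$. Furthermore, the point $\varphi_{c_0}^{-1}(\Phi(a))$ is mapped
to $x$ by $f^{t-1}$, and it lies in $f(V_{k+N+1})$ by (P2). There are at
most $d^N$ such points, since this is the degree of $f^{t-1}$ on
$f(V_{k+N+1})$. As $\Phi$ is injective, the claim follows.

For each of these zeros take a Riemann map $\De'\to\D$ that vanishes there,
and let $b$ be the product of these maps (an empty product is $1$). For
every $y\in\partial L(c_0)$, the function
$$
   b(c)\,\frac{y(c)-x(c)}{v(c)-x(c)}
$$
is holomorphic in $\De'$. By \eqref{half} and the Maximum Principle, its
absolute value is at most $1/2$. If $c\in\De''$, then $v(c)\in L(c)$, so we
can choose $y$ with $|y(c)-x(c)|\ge|v(c)-x(c)|>0$. Therefore
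$$
   |b|\le\tfrac12\quad\text{on }\De''.
$$
In particular the product is not empty, and $b:\De'\to\D$ is a proper map of
degree at most $d^N$. By \eqref{rule},
$$
   \mod(\De',\De'')\ge\frac{\log2}{2\pi d^N}.
$$
This bound does not depend on $k$.
\end{proof}

\subsection{The non-recurrent case}

This case is classical and does not depend on the degree. We include a
proof, which uses the thickening of pieces from \cite{M}.

Suppose that the critical orbit never returns to $Y^n$, where $n>n_*$. Then
Lemma~\ref{motion} applies with $t=1$ and every $s$. It gives nested pieces
$L_s(c)$, $c\in\De^n$, such that $c\in L_s(c)$ for $c\in\De^{n+s+1}$.

\begin{lemma}\label{contract}
For every $c\in\De^n$, $\diam L_s(c)\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Let $S$ be the complement of the union of the pieces of $f_c$ of depth $n$.
This set is closed and forward invariant, and it misses $0$, so $|f_c'|$ is
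bounded below on it. Choose neighborhoods of $\alpha_c$ and $\infty$ on
which $\inf|f_c'|>1$. After $n$ steps an orbit in $S$ lies in
$\Gamma_c\cup\{G_c\ge1\}$. Since $G_c\circ f_c=d\cdot G_c$, it spends a
uniformly bounded time outside the two neighborhoods. Hence $|(f_c^p)'|>1$
on $S$ for some $p$. It follows that $f_c$ expands the metric
$\sum_{j=0}^{p-1}|(f_c^j)'(z)|\,|dz|$ by a factor $\lambda>1$ near the
compact set $\partial S$.

We measure neighborhoods in this metric. Let $\hat Z_j$ be the
$r$-neighborhood of $Z_j(c)$. The inverse branches used in
Lemma~\ref{motion} are finite in number. So for small $r$, the $j$-th branch
extends to the $r$-neighborhood of $f_c(Z_j(c))$ and maps it into the
$(r/\lambda)$-neighborhood of $Z_j(c)$. Thus it maps $\hat Z_{j+1}$ into a
compact subset of $\hat Z_j$. These finitely many maps contract the
hyperbolic metrics of the domains $\hat Z_j$ uniformly, and the lemma
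follows.
\end{proof}

So the closures of the $L_s(c)$ shrink to a point $x(c)\in K(f_c)$. The
function $x$ is holomorphic on $\De^n$, being a bounded pointwise limit of
holomorphically moving points of $\partial L_s(c)$. Since $x(c)\ne c$ on the
non-empty set $\De^n\sm\MM$, the solutions of $x(c)=c$ are isolated. Every
point of $X=\bigcap_m\De^m$ is such a solution.

On the other hand, the pieces $L_s(c_0)=f(Y^{n+s+1})$ shrink to $c_0$, so
every critical piece compactly contains a deeper one. By (P2),
$X=\bigcap_m\overline{\De^m}$, which is connected. Hence $X=\{c_0\}$, and
Theorem~\ref{shrink} is proved. \qed

\subsection{End of the proof}\label{final}

Let $f=f_c$ be as in the Rigidity Theorem, and let $f_{\tilde c}$ be
combinatorially equivalent to it. There are three cases.

\smallskip
$\bullet$ \emph{The map $f$ is non-renormalizable and its critical orbit
misses $\alpha$.} Then $\tilde c=c$ by (P1) and Theorem~\ref{shrink}.

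\smallskip
$\bullet$ \emph{The map $f$ is non-renormalizable and $f^n(0)=\alpha$ for
some $n$.} Then two rays of $f^{-n}(\Gamma)$, with angles $\theta$ and
$\theta+1/d$, land at $0$. The corresponding rays of $f_{\tilde c}$ also
land together. Their landing point is fixed by the rotation
$z\mapsto e^{2\pi i/d}z$, so it is $0$. Thus for both maps the critical
point is strictly preperiodic, and the ray of angle $d\theta$ lands at the
critical value. By the Landing Theorem, both $c$ and $\tilde c$ are the
landing point of the parameter ray of angle $d\theta$.

\smallskip
$\bullet$ \emph{The map $f$ is renormalizable, finitely many times.} Its
last renormalization determines a little Multibrot copy $\MM'\ni c$ with a
straightening homeomorphism $\sigma:\MM'\to\MM$, see \cite{DH2,Sch}. The map
$f_{\sigma(c)}$ is non-renormalizable and has only repelling periodic
points. Here, as in \cite[\S4.3]{AKLS}, combinatorial equivalence means that
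$\tilde c\in\MM'$ and that $f_{\sigma(\tilde c)}$ is combinatorially
equivalent to $f_{\sigma(c)}$. By the first two cases
$\sigma(\tilde c)=\sigma(c)$, and so $\tilde c=c$. \qed

\end{document}
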